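# The Euler limit of a Kac gas at positive density, with no velocity cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the full compressible Euler equations from a stochastic gas of $N$ particles in dimension $d\ge2$. The particles fly freely with the physical kinetic energy $|v|^2/2$ and undergo random elastic binary collisions of finite range. The result includes the true hydrodynamic scaling, in which the range and the mean free path are both of order $N^{-1/d}$. It holds as long as the Euler solution is smooth, in relative entropy and with a polynomial rate. No bound on large velocities is assumed at positive times. The cubic energy current, the classical obstacle in this problem, is removed by weighting the $N$-particle entropy with the local temperature.

## 1. Introduction

Buttà, Hauray and Pulvirenti [BHP] motivate the BGK model by a stochastic gas with very frequent collisions, which one expects to thermalize locally. In their concluding section they single out the hydrodynamic density $N=\varepsilon^{-d}$, where $\varepsilon$ is the interaction range. Their method is limited to $\varepsilon\approx(\log N)^{-a}$. We return to the collisional gas itself and prove that, at this density, it thermalizes locally and follows the Euler equations.

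### 1.1 The model

A configuration is $\omega=(z_1,\dots,z_N)$, with $z_i=(x_i,v_i)\in\mathbb T^d\times\mathbb R^d$ and $d\ge2$. For $\sigma\in S^{d-1}$, the collision map
$$R_\sigma(v,v_*)=\big(v-(g\cdot\sigma)\sigma,\ v_*+(g\cdot\sigma)\sigma\big),\qquad g=v-v_*,$$
is an orthogonal involution of $\mathbb R^{2d}$ that preserves $v+v_*$. Fix a Lipschitz function $\varphi$ with $1_{[0,1]}\le\varphi\le1_{[0,2]}$, and put
$$\varphi_{ij}=\varphi(|x_i-x_j|/\varepsilon),\qquad n_i=\sum_{j=1}^N\varphi_{ij}\ge1 .$$
The gas is the Markov process with generator
$$\mathcal LG=\sum_i v_i\cdot\nabla_{x_i}G+\frac1\kappa\sum_{i\ne j}\varphi_{ij}\int b(n_i,v_i-v_j,\sigma)\,[G(\omega^{ij\sigma})-G(\omega)]\,d\sigma .$$
Here $d\sigma$ is normalized, $\omega^{ij\sigma}$ is obtained by applying $R_\sigma$ to $(v_i,v_j)$, and $\kappa$ is the Knudsen number. Mass, momentum and energy are conserved exactly.

The quantities $\varepsilon,\kappa,b$ may depend on $N$. We assume the following, for fixed $C_0\ge1$ and $0<\alpha\le1/d$.

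**(A1)** $C_0^{-1}N^{-1/d}\le\varepsilon\le C_0\kappa$ and $\kappa\le C_0N^{-\alpha}$.

**(A2)** The kernel $b$ is measurable, is invariant under $g\mapsto g-2(g\cdot\sigma)\sigma$, and satisfies
$$\frac{\min(1,|g\cdot\sigma|^2)}{C_0\,(n+N\varepsilon^d)}\le b(n,g,\sigma)\le C_0\,\frac{\kappa^{-1/8}+|g|}{n}\qquad(n\ge1).$$

**(A3)** $|b(n,g,\sigma)-b(n',g',\sigma)|\le C_0N(1+|g|+|g'|)(|n-n'|+|g-g'|)$.

There are two main examples. In both, $B=1$ or $B=|g\cdot\sigma|$, the hard-sphere cross-section.

* $b=B/n$. The collision frequency is normalized by the local density. For $B=1$ this is a conservative binary analogue of the constant-frequency dynamics of [BHP].
* $b=\min\{B/(N\varepsilon^d),\ (\kappa^{-1/8}+|g|)/n\}$. This is the inhomogeneous Kac model underlying Bird's Monte Carlo method [BPS], with the rates saturated in extreme configurations. In local equilibrium, the probability that the saturation is active for any pair is smaller than every power of $N^{-1}$.

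### 1.2 The theorem

Let $(\rho,u,\theta)\in C^2([0,T]\times\mathbb T^d)$, with $\rho,\theta>0$ and $\int\rho\,dx=1$, solve
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \rho(\partial_t+u\cdot\nabla)u+\nabla(\rho\theta)=0,\qquad(\partial_t+u\cdot\nabla)\theta+\tfrac2d\theta\operatorname{div}u=0 .$$
Set $M_t(x,v)=\rho(2\pi\theta)^{-d/2}e^{-|v-u|^2/2\theta}$. Write $W_t$ for the law of the gas, $\mathcal H(\cdot|\cdot)$ for relative entropy, and $\langle v\rangle^2=1+|v|^2$.

**Theorem 1.** *Assume (A1)–(A3). Let $W_0$ be symmetric, with $\mathcal H(W_0|M_0^{\otimes N})\le C_0N^{1-\alpha}$. Then, for all large $N$,*
$$\sup_{t\le T}\ \frac1N\,\mathcal H(W_t|M_t^{\otimes N})\le CN^{-\alpha/17}.\tag{1}$$
*Moreover, for every $\chi\in C^1$ with $|\chi|+|\nabla_{x,v}\chi|\le\langle v\rangle^2$,*
$$\sup_{t\le T}\ \mathbb E\Big|\frac1N\sum_i\chi(z_i(t))-\int\chi M_t\Big|\le CN^{-\alpha/17}.\tag{2}$$
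*The constant depends only on $d,\alpha,C_0,\varphi,T$ and the Euler solution.*

Thus the empirical mass, momentum and energy converge to the Euler solution. By (1) and Pinsker's inequality, each $k$-particle marginal converges to $M_t^{\otimes k}$ in $L^1$. The hydrodynamic scaling is the case $\varepsilon=\kappa=N^{-1/d}$.

### 1.3 Previous results and what is new

The basic result at positive density is due to Olla, Varadhan and Yau [OVY]. They used the relative entropy method [Y] to derive the Euler equations for Hamiltonian particles with a conservative noise. They had to replace $|v|^2/2$ by a kinetic energy with bounded gradient, because entropy does not control the current $v|v|^2$. In the quantum setting, Nachtergaele and Yau [NY] keep the quadratic energy but assume a Gaussian momentum bound at all times. They note that this bound is unproved even classically. The obstacle is absent for chains in Lagrangian coordinates [BO].

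Other derivations pass through a kinetic equation. Lachowicz and Pulvirenti [LP] treat a stochastic gas in a mean-field regime. Deng, Hani and Ma [DHM] treat deterministic hard spheres at vanishing density, with inverse Knudsen number at most of order $(\log\log N)^{1/2}$. For the inhomogeneous Kac model at positive density, Buttà, Pulvirenti and Simonella [BPS] state the hydrodynamic limit at a formal level.

To my knowledge, Theorem 1 is the first unconditional derivation of the full Euler system in dimension $d\ge2$ from a conservative gas with the physical kinetic energy, in the hydrodynamic scaling. It is also quantitative, although the randomness acts only on the velocities.

The theorem does not cover an interaction potential as in [OVY], unsaturated Kac rates, the dilute regime $N\varepsilon^d\to0$, or shocks. It concerns the fluid regime and does not derive the BGK equation.

### 1.4 The method

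For fluid equations, the cubic flux disappears if one multiplies the relative entropy density by $\theta$. This is the relative energy of [D, FN]. An $N$-particle law has no canonical entropy density, so we use instead
$$\Phi=\int_0^\infty\big(\text{relative entropy of the particles in }\{\theta>a\}\big)\,da .$$
This is the Lovász extension [L] of the entropy, viewed as a set function. It trades the cubic flux for a flux of entropy.

The gas is shadowed by a finite Markov chain in which the entropy per particle is $O(\log N)$. The new flux is then at most $C|v|\log N$ per particle. This leads to a Gronwall factor $e^{C\sqrt{\log N}}=N^{o(1)}$, which any polynomially small error can absorb. Section 5 proves a local equilibrium estimate with such an error, by averaging along free flight.

### 1.5 Conventions

Throughout, $N$ is large and
$$K=K_0\sqrt{\log N},\qquad \ell=\lfloor\kappa^{-1/8}\rfloor,\qquad\lambda=\frac{N^{-1/d}}{2C_0},\qquad\delta=N^{-20}.$$
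Then $2\lambda\le\varepsilon$, $\ \kappa\le\ell^{-8}$, $\ \log\ell\ge cK^2$, $\ K^2\le\ell$, and $\varepsilon^{-1}+\kappa^{-1}\le CN^{1/2}$.

In every Gaussian weight $e^{-c|v|^2}$ below, $c$ depends only on the Euler solution. We fix $K_0$ so large that these weights, with any polynomial factors that occur, have mass $O(N^{-10})$ on $\{|v|>K\}$. Riemann sums of mesh $\delta$ of such functions, whether or not restricted to $|v|\le K$, then equal the full integrals up to $O(N^{-10})$.

We repeatedly use the entropy inequality $\mathbb E_FG\le\mathcal H(F|\nu)+\log\mathbb E_\nu e^G$.

## 2. A finite-state copy of the gas

Let
$$Z=(\delta^2\mathbb Z^d/\mathbb Z^d)\times\{v\in\delta\mathbb Z^d:|v|\le N\},$$
so that $|Z|\le N^C$. For $s\in\delta\mathbb Z$, the free flight $S_s(x,v)=(x+sv,v)$ permutes $Z$.

We define a right-continuous chain on $Z^N$. At the *streaming times* $\delta,2\delta,\dots$, the map $S_\delta$ is applied to all particles. In between, the positions are frozen and collisions occur as follows.

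A collision is a tuple $\gamma=(\omega,i,j,\sigma,\xi)$ with $i\neq j$ and $\xi\in[-\delta/2,\delta/2)^{2d}$. Put $(\hat v,\hat v_*)=(v_i,v_j)+\xi$ and write
$$R_\sigma(\hat v,\hat v_*)=(v_i',v_j')+\xi',$$
with $v_i',v_j'\in\delta\mathbb Z^d$ and $\xi'$ in the same cube. We allow only collisions with $|v_i'|,|v_j'|\le N$, and denote the new configuration by $\omega'$.

Let $d\gamma$ be counting measure in $(\omega,i,j)$ times the uniform probability in $(\sigma,\xi)$. Set
$$\Lambda(\gamma)=\varphi_{ij}\,b(n_i,\hat v-\hat v_*,\sigma),\qquad dm=\Lambda\,d\gamma .$$
The chain jumps from $\omega$ to $\omega'$ with rate $\kappa^{-1}dm$. The map $\gamma\mapsto(\omega',i,j,\sigma,\xi')$ is an involution of the allowed collisions that preserves both $d\gamma$ and $\Lambda$. We call it *reversal*. For a function $G$ of the configuration, we write $G'=G(\omega')$.

We have
$$\sum_j\frac{\varphi_{ij}}{n_i}=1,\qquad\sum_i\frac{\varphi_{ij}}{n_i}\le C.\tag{3}$$
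For the second bound, cover the ball of radius $2\varepsilon$ around $x_j$ by $C$ sets of diameter at most $\varepsilon$. If one of them contains $k$ particles, each of these has $n_i\ge k$.

By (A2) and (3), the $m$-mass of the collisions starting from $\omega$ is at most $C\sum_i(\ell+|v_i|)\le CN^2$. In particular, the total jump rate is at most $N^3$.

Write $E(\omega)=\sum|v_i|^2$, $\ H_{\rm in}=\mathcal H(W_0|M_0^{\otimes N})$ and $\mathcal G=\{E\le N^2/4\}$. For small $c$, the mean of $e^{2cE}$ under $M_0^{\otimes N}$ is at most $e^{CN}$. The entropy inequality and Markov's inequality give
$$\mathbb E_{W_0}E\le CN,\qquad W_0(\mathcal G^c)\le C/N,\qquad\mathbb E_{W_0}[E\,1_{\mathcal G^c}]\le C(H_{\rm in}+1).\tag{4}$$

Start the chain from $W_0(\cdot\,|\mathcal G)$, rounded to the nearest lattice point. Its law $F_t$ is symmetric. Each jump changes $E$ by at most $CN\delta$. Hence $\mathbb E_{F_t}E\le CN$ for $t\le T$, and
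$$\int F_t\,dm\le C\ell N.\tag{5}$$

**Lemma 2.** *The chain can be coupled with the gas conditioned on $\mathcal G$ so that, with probability at least $1-CN^{-8}$, all positions and velocities differ by at most $CN^6\delta$ throughout $[0,T]$.*

*Proof.* Give each ordered pair a Poisson clock of rate $N^2$, with independent uniform marks $\sigma$, $\xi$ and $a\in[0,N^2]$. Each process accepts a ring if $a$ is below its own collision rate, which is at most $CN^{3/2}$. Except with probability $e^{-N}$, there are at most $N^5$ rings.

Consider the evolution until the first disagreement or the $N^5$-th ring. Since $R_\sigma$ is a linear isometry, each collision increases the Euclidean distance between the two velocity vectors by at most $C\delta$. This distance therefore stays below $CN^5\delta$. The speeds in the gas are at most $N/2$, so no collision of the chain is disallowed. Integrating the velocities shows that the positions differ by at most $CN^6\delta$. This includes an error $CN\delta$ for each time step containing a ring.

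By (A2) and (A3), the two rates for a pair then differ by at most $CN^4\cdot N^6\delta$. Summing over pairs, a disagreement occurs with probability at most $CN^{12}\delta$. ∎

In Sections 3–5, $\mathbb E$ refers to the chain.

## 3. Local entropy

At time $t$, all Euler fields are evaluated at time $\delta\lfloor t/\delta\rfloor$. We omit this argument.

Let $\eta_z$ be the number of particles at $z\in Z$, and let $f_z=\mathbb E\eta_z$. Let $\nu$ be the law of independent Poisson variables with means
$$\mu_z=N\delta^{3d}M(z).$$
For $A\subset Z$, let $H_A$ be the relative entropy of $\eta_A=(\eta_z)_{z\in A}$ with respect to the corresponding marginal of $\nu$. Put $H=H_Z$, so that $0\le H_A\le H$. With $\operatorname{Ent}$ denoting Shannon entropy,
$$H_A=\mathcal E(A)+\sum_{z\in A}(\mu_z-f_z\log\mu_z),\qquad \mathcal E(A)=-\operatorname{Ent}(\eta_A)+\sum_{z\in A}\mathbb E\log\eta_z!\,.$$

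Initially,
$$H(0)\le2H_{\rm in}+C\log N.\tag{6}$$
Indeed, after conditioning on $\mathcal G$ the relative entropy is at most $2(H_{\rm in}+\log2)$, and rounding both measures cannot increase it. The $M_0$-mass of the cell of $z$ is at most $e^{CN\delta}\mu_z/N$, and $\sum\mu_z\le N+1$. Now (6) follows from Stirling's formula and the identity
$$H=\mathbb E\log\Big(N!\,F\,e^{\sum\mu_z}\Big/\prod_i\mu_{z_i}\Big).$$

Order the sites of $Z$ so that $\theta(x)$ is nonincreasing, and define
$$e_z=-\operatorname{Ent}(\eta_z\mid\text{earlier sites})+\mathbb E\log\eta_z!\,,\qquad h_z=e_z+\mu_z-f_z\log\mu_z .$$

**Lemma 3.** *We have $h_z\ge0$ and $\sum_zh_z=H$. For every $A\subset Z$,*
$$\mathcal E(A)\le\sum_{z\in A}e_z,\qquad H_A\le\sum_{z\in A}h_z,\tag{7}$$
*with equality for the sets $A_a=\{z:\theta(x)>a\}$. Moreover,*
$$|e_z|\le CK^2f_z+\frac2{N^2|Z|}.\tag{8}$$

*Proof.* The number $h_z$ is a conditional relative entropy, so it is nonnegative. Expand $\operatorname{Ent}(\eta_A)$ by the chain rule. Conditioning on all earlier sites, instead of only those in $A$, decreases each term. This proves (7), with equality for initial segments.

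For (8), compare $\eta_z$ with the geometric law $(1-q)q^k$, where $q=(N^2|Z|)^{-1}$. This gives $\operatorname{Ent}(\eta_z)\le f_z\log(1/q)+2q$. Also $\log\eta_z!\le\eta_z\log N$. ∎

For $r\in\{\lambda,2\varepsilon\}$, call a particle *$r$-crowded* if more than $\ell Nr^d$ particles lie within distance $r$ of it.

**Lemma 4.** *For $s\in\delta\mathbb Z$ and $r\in\{\lambda,2\varepsilon\}$,*
$$\mathbb E\sum_i|v_i|^21_{|v_i|>K}+K^2\,\mathbb E\,\#\{r\text{-crowded particles of }S_s\omega\}\le C(H+1).$$

*Proof.* The first term is controlled by the entropy inequality, since $\sum_{|v|>K}\mu_z(e^{c|v|^2}-1)\le1$.

For the second, partition the torus into cubes $Q$ of side between $r$ and $2r$. Let $n_Q$ count the particles of $S_s\omega$ in $Q$, and put $n_0=3^{-d}\ell Nr^d\ge c\ell$. Suppose $Q$ contains a crowded particle. Then the most populated of the $3^d$ cubes adjacent or equal to $Q$ has more than $n_0$ particles, and at least $n_Q$. The number of crowded particles is therefore at most $3^d\sum_Qn_Q1_{n_Q>n_0}$.

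Under $\nu$, the $n_Q$ are independent Poisson variables with means at most $CNr^d$. Hence
$$\mathbb E_\nu\exp\big(\tfrac12(\log\ell)\,n_Q1_{n_Q>n_0}\big)\le1+\sum_{n>n_0}\Big(\frac{CNr^d\sqrt\ell}{n}\Big)^n\le1+e^{-c\ell}.$$
There are at most $CN$ cubes, and $\log\ell\ge cK^2$. The entropy inequality completes the proof. ∎

## 4. The temperature-weighted entropy

Let $\theta_-$ and $\theta_+$ be the minimum and maximum of $\theta$ on $[0,T]\times\mathbb T^d$. Define
$$\Phi=\int_0^\infty H_{A_a}\,da=\sum_z\theta(x)h_z,\qquad D=\int\big(\sqrt{F'}-\sqrt F\big)^2dm .$$
Then $\theta_-H\le\Phi\le\theta_+H$. The reason for the weight is the identity
$$-\theta\log\mu_z=\tfrac12|v|^2-u\cdot v+\beta_0(t,x),\tag{9}$$
where $\beta_0$ has Lipschitz constant at most $CK^2$. The coefficient of $|v|^2$ is constant.

### 4.1 Collisions

**Proposition 5.** *Between streaming times,*
$$\frac{d\Phi}{dt}\le-\frac{\theta_-}\kappa D+C\Big(H+\frac N\ell\Big).$$

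*Proof.* Let $g_a$ be the density of the law of $\eta_{A_a}$ with respect to the weights $\prod_{z\in A_a}1/\eta_z!$. Then $\mathcal E(A_a)=\mathbb E\log g_a$, and
$$\kappa\frac d{dt}\mathcal E(A_a)=\int F\log\frac{g_a'}{g_a}\,dm .\tag{10}$$
The chain is finite and has symmetric rates. So, strictly between streaming times, the support of $F$ is a fixed union of communicating classes, and (10) is well defined.

Let $a_-(x)$ and $a_+(x)$ be the minimum and maximum of $\theta$ on the closed ball of radius $2\varepsilon$ around $x$. They differ by at most $C\varepsilon$. Collisions with $a\ge a_+(x_i)$ do not change $\eta_{A_a}$.

*Interior collisions.* If $a<a_-(x_i)$, the rate and the outcome of the collision depend only on the particles in $A_a$. Since $\log y\le y-1$, these collisions contribute to (10) at most
$$\sum_k\frac1{k!}\int(g_a'-g_a)\,dm_k=0 .$$
Here $m_k$ is the measure of interior collisions for $k$ labelled particles in $A_a$, which is invariant under reversal.

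If $a<\theta_-$, every collision is interior and $g_a=N!F$. In that case (10) equals $-\frac12\int(F'-F)\log(F'/F)\,dm\le-2D$.

Combining these facts with (9), we obtain
$$\kappa\frac{d\Phi}{dt}\le-2\theta_-D+\int FX\,dm,\tag{11}$$
where
$$X=\int_{a_-(x_i)}^{a_+(x_i)}\log\frac{g'_a}{g_a}\,da+\sum_{k\in\{i,j\}}\Big[\frac{|v_k'|^2-|v_k|^2}2-u(x_k)\cdot(v_k'-v_k)\Big].$$
The function $X$ changes sign under reversal.

*An upper bound on $X$.* Let $G_a(\eta)$ be the maximum of $g_a(\bar\eta)/g_a(\eta)$ over all $\bar\eta$ obtained by moving at most two particles within $A_a$. This relation between $\eta$ and $\bar\eta$ is symmetric. Each configuration has at most $(N|Z|)^2$ neighbours, and the factorial weights of neighbours differ by a factor at most $N^2$. Thus $\mathbb EG_a\le N^4|Z|^2$.

Since $(\log_+y)^2\le y$, for $C$ large the variable $Y_a=\log_+(G_aN^{-C})$ satisfies $\mathbb EY_a^2\le N^{-10}$. We also have $\log(g_a'/g_a)\le C\log N+Y_a$.

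A lattice collision conserves energy up to $CN\delta$ and momentum up to $C\delta$, and $|u(x_i)-u(x_j)|\le C\varepsilon$. Therefore, with $Y=\int_0^{\theta_+}Y_a\,da$,
$$X_+\le C\varepsilon(K^2+|v_i|+|v_j|)+Y(\omega),\qquad\mathbb EY^2\le CN^{-10}.\tag{12}$$

*Slow collisions.* Call a collision slow if $|v_i|,|v_j|,|v_i'|,|v_j'|\le2\ell$. This set is invariant under reversal. Use $(F-F')_+\le2\sqrt F\,|\sqrt F-\sqrt{F'}|$, together with (5) and (12):
$$\int_{\rm slow}FX\,dm=\int_{\rm slow}(F-F')X_+\,dm\le\theta_-D+C\int_{\rm slow}FX_+^2\,dm\le\theta_-D+C\varepsilon^2\ell^3N+CN^{-8}.$$

*The remaining collisions.* Here $V=\max(|v_i|,|v_j|)>\ell$. Thus $\Lambda\le CV\varphi_{ij}/n_i$ and $X_+\le C\varepsilon V+Y$. By (3) and Lemma 4, these collisions contribute at most
$$C\varepsilon\,\mathbb E\sum_i|v_i|^21_{|v_i|>\ell}+CN^{-3}\le C\varepsilon(H+1).$$

Insert both bounds in (11) and divide by $\kappa$. The result follows from $\varepsilon\le C_0\kappa$ and $\kappa\ell^3\le1/\ell$. ∎

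### 4.2 Streaming

Define
$$P=\theta\,(\partial_t+v\cdot\nabla_x)\log M,\qquad J(t)=\mathbb E\sum_iP(z_i)1_{|v_i|\le K}.$$
Put $V=v-u$, and let $\Sigma$ be the traceless part of $\nabla u$. The Euler equations give
$$P=V\cdot\Sigma V+(V\cdot\nabla\theta)\Big(\frac{|V|^2}{2\theta}-\frac{d+2}2\Big).\tag{13}$$
In particular, $P$ is orthogonal to $1$, $v$ and $|v|^2$ in $L^2(M\,dv)$.

**Proposition 6.** *At a streaming time $t$,*
$$\Phi(t)-\Phi(t-)\le\delta\,|J(t-)|+C\delta K\,(H(t-)+1).$$

*Proof.* Unmarked quantities refer to time $t-$. Let $\tilde\theta_z$ and $\tilde\mu_z$ be the new values of $\theta$ and $\mu$ at the site $S_\delta z$. Streaming only permutes the sites. Applying (7) to the sets $\{\tilde\theta>a\}$ and integrating in $a$ gives
$$\Phi(t)-\Phi(t-)\le\sum_z\Big[\tilde\theta(e_z+\tilde\mu-f_z\log\tilde\mu)-\theta(e_z+\mu-f_z\log\mu)\Big].$$
Note that $|\tilde\theta-\theta|\le C\delta\langle v\rangle$.

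For $|v|>K$, (8) and (9) bound the summand by
$$C\delta|v|(K^2+|v|)f_z+\frac{C\delta}{N|Z|}+C\delta\,N\delta^{3d}e^{-c|v|^2}.$$
In this range $|v|(K^2+|v|)\le2K|v|^2$. By Lemma 4, the sum over these sites is at most $C\delta K(H+1)$.

For $|v|\le K$, write the summand as
$$(\tilde\theta-\theta)h_z+\tilde\theta\,\big[\tilde\mu-\mu-f_z\log(\tilde\mu/\mu)\big].$$
The first terms sum to at most $C\delta KH$. By Taylor's formula, the second term equals
$$\delta P(z)(\mu_z-f_z)+O\big(\delta^2K^6(\mu_z+f_z)\big).$$
Finally, $\sum_{|v|\le K}\mu_zP(z)=O(1)$, because $\int PM\,dv=0$. ∎

## 5. A quantitative local equilibrium estimate

Let $H^*(t)=\sup_{s\le t}H(s)$. This section proves the following bound. It is essential that $H^*$ is multiplied only by $K$, although $P$ can be as large as $K^3$.

**Proposition 7.** *For $t\le T$,*
$$\int_0^t|J|\le CK\int_0^tH^*+\frac{CK^3N}\ell+CK^3\ell^{7/2}\int_0^t\sqrt{ND}.$$

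We construct an observable $\Psi$ whose mean is controlled by $D$. We then show that its average along free flight has mean $J/2$, up to admissible errors.

### 5.1 An algebraic identity

With $V=v-u$, set
$$p(x,v)=\Sigma V+\frac{(d+1)|V|^2\nabla\theta-2(V\cdot\nabla\theta)V}{2(d-1)\theta}-\frac{d+2}2\nabla\theta .$$
Direct calculation gives $p\cdot V=P$, $\ \int pM\,dv=0$ and $\operatorname{div}_vp=0$. Define
$$q_x(v,v_*)=p(x,v)\cdot(v-v_*).$$
Then
$$\int q_x(v,v_*)M(x,v_*)\,dv_*=\rho(x)P(x,v),\qquad\int q_x(v,v_*)M(x,v)\,dv=0.\tag{14}$$

**Lemma 8.** *There is a polynomial $\psi_x(v,v_*)$ of degree at most three, with uniformly bounded coefficients, such that $q_x=\int(\psi_x\circ R_\sigma-\psi_x)\,d\sigma$.*

*Proof.* Equip the polynomials of degree at most three on $\mathbb R^{2d}$ with the standard Gaussian inner product. The operator $\psi\mapsto\int(\psi\circ R_\sigma-\psi)\,d\sigma$ is self-adjoint on this finite-dimensional space. Its quadratic form is $-\frac12\int\|\psi\circ R_\sigma-\psi\|^2d\sigma$. So its kernel consists of polynomials that are constant on each sphere where $v+v_*$ and $|v-v_*|$ are fixed.

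On such a sphere, $v-v_*$ is a constant multiple of the outer normal at $v$. The average of $q_x$ is therefore proportional to the flux of $p$, which vanishes since $\operatorname{div}_vp=0$. Hence $q_x$ is orthogonal to the kernel and lies in the range. The solution $\psi_x$ can be chosen to depend linearly on $q_x$. ∎

Let $\zeta(v,v_*)$ be the function of $(|v|^2+|v_*|^2)^{1/2}$ that equals $1$ up to $2K$, vanishes beyond $3K$, and is linear in between. It is invariant under $R_\sigma$. Both $\zeta q_x$ and $\zeta\psi_x$ are $CK^2$-Lipschitz in the velocities, and
$$|\zeta q_x|\le CK\min(\langle v\rangle^2,K^2).\tag{15}$$

### 5.2 The observable

Choose $\tau\in\delta\mathbb N\cap[\ell\lambda,2\ell\lambda]$. Put $s_k=k\tau$ for $1\le k\le\ell$, and $s_*=\ell\tau$. Then
$$s_*\le C\ell^2\kappa\le C\ell^{-6}.$$
Fix $t\ge s_*$. Until Section 5.5, the Euler fields in all observables are those attached to time $t$.

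Colour each particle red or blue with probability $1/2$, independently of everything else. Colour the particles under $\nu$ in the same way. Under $\nu$, the two colours form independent Poisson fields with means $\mu_z/2$. Colouring does not change any of the relative entropies $H_A$.

For a lattice point $x$, let $\langle G\rangle_x$ be the average of $G(v_j)$ over the blue particles with $|x_j-x|<\lambda$. Set it to zero if there are none. Put
$$\beta=\tfrac12N\delta^{2d}\,\#\{\text{lattice points }x:|x|<\lambda\},\qquad\pi(x)=1-e^{-\beta\rho(x)}.$$
Both quantities are bounded above and below by positive constants.

For a lattice vector $y$ with $|y|<\varepsilon/2$, define
$$Q^y(z;\omega)=\pi(x)^{-1}\big\langle(\zeta q_x)(v,\cdot)\big\rangle_{x+y}.$$
This depends only on the blue particles of $\omega$, and it obeys the bound (15). With $\operatorname{Av}_y$ the uniform average over these vectors, set
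$$\Psi(\omega)=\operatorname{Av}_y\sum_{i\text{ red, not }\lambda\text{-crowded}}Q^y(z_i;\omega).$$

### 5.3 The mean of $\Psi$

**Lemma 9.** *For $s\in\{s_1,\dots,s_\ell\}$,*
$$|\mathbb E_t\Psi(S_{-s}\omega)|\le CK(H^*(t)+1)+CK^3\ell^{3/2}\Big(\sqrt{ND(t-s)}+\frac1\kappa\int_{t-s}^t\sqrt{ND}\Big).$$

*Proof.* We may fix the colours.

*Step 1: the mean of $\Psi$ at time $t-s$.* Remove from $\Psi$ the terms with $i$ being $2\varepsilon$-crowded. By (15) and Lemma 4, this costs at most $CK(H^*(t)+1)$. What remains has the form
$$\sum_{i\ne j}w_{ij}\,(\zeta q_{x_i})(v_i,v_j),$$
with weights $w_{ij}\ge0$ that depend only on positions and colours. They satisfy $\sum_jw_{ij}\le C$. The average over $y$ gives
$$w_{ij}\le C(\lambda/\varepsilon)^d\le C/(N\varepsilon^d).$$
If $w_{ij}>0$, then $\varphi_{ij}=1$ and $n_i\le C\ell N\varepsilon^d$.

Put
$$\Delta(\gamma)=(\zeta\psi_{x_i})(R_\sigma(\hat v,\hat v_*))-(\zeta\psi_{x_i})(\hat v,\hat v_*).$$
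This vanishes on disallowed collisions and changes sign under reversal. By Lemma 8, the mean of the remaining sum is $\int Fw_{ij}\Delta\,d\gamma+O(K^2\delta N)$.

With $g=\hat v-\hat v_*$, we have $\Delta^2\le CK^6\min(1,|g\cdot\sigma|^2)$. The lower bound in (A2) therefore gives $w_{ij}\Delta^2\le CK^6\ell\Lambda$. By reversal and Cauchy–Schwarz,
$$\begin{aligned}\Big|\int Fw_{ij}\Delta\,d\gamma\Big|&=\frac12\Big|\int(F-F')w_{ij}\Delta\,d\gamma\Big|\\&\le\Big(\int(\sqrt F-\sqrt{F'})^2w_{ij}\Delta^2d\gamma\Big)^{1/2}\Big(\int Fw_{ij}\,d\gamma\Big)^{1/2}\le CK^3\sqrt{\ell ND(t-s)}.\end{aligned}$$

*Step 2: from $t-s$ to $t$.* A ball of radius $\lambda$ contains at most $C\ell$ particles that are not $\lambda$-crowded. Consequently, changing the position and velocity of one particle affects at most $C\ell$ terms of $\Psi$ for each $y$. It thus changes $\Psi$ by at most $C\ell K^3$.

For $t'\in[t-s,t]$, let $G=\Psi\circ S_{-k\delta}$, where $k$ is the number of streaming times in $(t-s,t']$. The mean $\mathbb E_{t'}G$ does not jump at streaming times. Between them, reversal, Cauchy–Schwarz and (5) give
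$$\Big|\frac d{dt'}\mathbb E_{t'}G\Big|=\frac1{2\kappa}\Big|\int(F-F')(G'-G)\,dm\Big|\le\frac{C\ell K^3}\kappa\sqrt{\ell ND}.$$
Integrating over $[t-s,t]$ completes the proof. ∎

### 5.4 Averaging along free flight

In this subsection all expectations are at time $t$. Fix $y$. For $|v|\le K$, put
$$\Xi_k(z)=Q^y(S_{-s_k}z;S_{-s_k}\omega)-P(z),\qquad\Xi=\frac1\ell\sum_{k=1}^\ell\Xi_k .$$
Set both to zero for $|v|>K$. They depend only on the blue particles and are bounded by $CK\langle v\rangle^2$.

**Lemma 10.** *Uniformly in $y$, $\ \big|\mathbb E\sum_{i\text{ red}}\Xi(z_i)\big|\le CK(H+N/\ell)$.*

*Proof.* Let $Y_z=\pm\Xi(z)/(C_1K)$, with $C_1$ so large that $Me^{|Y_z|}\le Ce^{-c|v|^2}$. Conditioning on the blue field gives
$$\mathbb E_\nu\exp\Big(\sum_{i\text{ red}}Y_{z_i}-\frac12\sum_z\mu_z(e^{Y_z}-1)\Big)=1 .$$
Apply the entropy inequality and use $e^Y-1\le Y+Y^2e^{|Y|}$. We obtain
$$\Big|\mathbb E\sum_{i\text{ red}}\Xi(z_i)\Big|\le C_1KH+I_1+\frac CK\,I_2,\tag{16}$$
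where
$$I_1=\mathbb E\Big|\sum_z\mu_z\Xi(z)\Big|,\qquad I_2=N\delta^{3d}\sum_ze^{-c|v|^2}\,\mathbb E\,\Xi(z)^2 .$$

*Step 1: the linear term.* Recall that $\sum_{|v|\le K}\mu_zP(z)=O(1)$. Change variables by $S_{s_k}$, and use $|M(S_sz)-M(z)|\le Cse^{-c|v|^2}$. This gives
$$\sum_z\mu_z\Xi_k(z)=\sum_{z:\,|v|\le K}\mu_zQ^y(z;S_{-s_k}\omega)+O(Ks_*N+1).$$
For fixed $x$ and $v_*$, consider $\delta^d\sum_{|v|\le K}M(x,v)(\zeta q_x)(v,v_*)$. This is always $O(K)$. If $|v_*|\le K$, then $\zeta=1$, and the sum is $O(KN^{-10})$ by the second identity in (14).

Each blue particle with speed above $K$ affects a set of points $x$ with $N\delta^{2d}\#\{x\}\le C$. By Lemma 4,
$$I_1\le C(H+1+Ks_*N).\tag{17}$$

*Step 2: making the $\Xi_k$ independent.* The variable $\Xi_k(z)$ depends only on the blue particles in
$$\mathcal C_k(z)=\{(x_*,v_*)\in Z:\ |x_*-x-s_k(v_*-v)-y|<\lambda\}.$$
For each fixed $v$ and $z_*$,
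$$N\delta^{2d}\,\#\{x:z_*\in\mathcal C_k(x,v)\}=2\beta\le C.\tag{18}$$

Call $v$ and $v_*$ *resonant* if $j\tau(v-v_*)$ is within $2\lambda$ of $\mathbb Z^d$ for some $1\le j\le\ell$. If $z_*$ belongs to two different sets $\mathcal C_k(z)$, then $v$ and $v_*$ are resonant.

Fix $v_*$ and $j$. Since $2Ks_*<1/2$, the corresponding velocities $v$ with $|v|\le K$ form a set of diameter at most $4\lambda/(j\tau)\le4/(j\ell)$. As $d\ge2$,
$$\delta^d\,\#\{v:|v|\le K,\ v\text{ resonant with }v_*\}\le C\sum_j(j\ell)^{-d}\le C\ell^{-2}.\tag{19}$$

Define $\Xi_k^\circ(z)$ and $\Xi^\circ(z)$ in the same way as $\Xi_k(z)$ and $\Xi(z)$, after deleting the blue particles resonant with $v$. For fixed $z$, the $\Xi_k^\circ(z)$ depend on disjoint sets of sites. They are therefore independent under $\nu$.

The square $(\Xi_k-\Xi_k^\circ)^2$ is at most $CK^2\langle v\rangle^4$ times the number of resonant particles in $\mathcal C_k(z)$. Sum over the $N$ particles, using (18) and (19):
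$$N\delta^{3d}\sum_ze^{-c|v|^2}(\Xi-\Xi^\circ)^2\le CK^2N\ell^{-2}.\tag{20}$$

*Step 3: the mean under $\nu$.* Let $|v|\le K$ and $x^k=x-s_kv$. Under $\nu$, the velocities of the retained blue particles in $\mathcal C_k(z)$ form a Poisson field. A site of $\mathcal C_k(z)$ has $|x_*-x^k|\le\varepsilon+s_*|v_*|$. Use this fact, the Gaussian tail bound, and (19) with $v$ and $v_*$ exchanged. They show that the intensity of this field differs from $\beta\delta^dM(x^k,v_*)$ by at most $C\ell^{-2}$ in total variation.

The field can thus be coupled to one with exactly that intensity, with failure probability at most $C\ell^{-2}$. The latter field is nonempty with probability $\pi(x^k)+O(N^{-10})$. Given their number, its points are independent, with law proportional to $M(x^k,\cdot)$. By the first identity in (14), the mean of $Q^y$ for this field is $P(x^k,v)+O(N^{-1})$.

Since $|P(x^k,v)-P(x,v)|\le Cs_*\langle v\rangle^4$, we conclude that
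$$|\mathbb E_\nu\Xi^\circ(z)|\le CK\langle v\rangle^4\ell^{-2}.$$

*Step 4: the quadratic term.* By Steps 2 and 3 and Hoeffding's inequality,
$$\mathbb E_\nu\exp\Big(\frac{c\,\ell\,\Xi^\circ(z)^2}{K^2\langle v\rangle^8}\Big)\le C.$$
Apply the entropy inequality on the set $\mathcal C(z)=\bigcup_k\mathcal C_k(z)$:
$$\mathbb E\,\Xi^\circ(z)^2\le\frac{CK^2\langle v\rangle^8}\ell\,\big(H_{\mathcal C(z)}+1\big).$$
For each $v$, (7) and (18) give the Shearer-type bound
$$N\delta^{2d}\sum_xH_{\mathcal C(x,v)}\le\sum_{z_*}h_{z_*}\,N\delta^{2d}\,\#\{x:z_*\in\mathcal C(x,v)\}\le C\ell H .$$
Together with (20), this yields $I_2\le CK^2(H+N/\ell)$. Insert this bound and (17) in (16). ∎

### 5.5 Proof of Proposition 7

In $\Psi(S_{-s_k}\omega)$, restore the $\lambda$-crowded red particles and discard the red particles with speed above $K$. By (15) and Lemma 4, the mean changes by at most $CK(H(t)+1)$. Each particle is red with probability $1/2$, so
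$$\frac1\ell\sum_k\mathbb E_t\Psi(S_{-s_k}\omega)=\frac{J(t)}2+\operatorname{Av}_y\mathbb E_t\sum_{i\text{ red}}\Xi(z_i)+O\big(K(H(t)+1)\big).$$
For $t\ge s_*$, Lemmas 9 and 10 now give
$$|J(t)|\le CK\Big(H^*(t)+\frac N\ell\Big)+CK^3\ell^{3/2}\Big(\frac1\ell\sum_k\sqrt{ND(t-s_k)}+\frac1\kappa\int_{t-s_*}^t\sqrt{ND}\Big).$$
For $t<s_*$, use $|J|\le CK^3N$. Integrate in time, and use $s_*/\kappa\le C\ell^2$ and $s_*\le C/\ell$. ∎

## 6. Proof of Theorem 1

**The entropy of the chain.** Within one time step, $J$ varies by at most $CK^3N\cdot N^3\delta\le1$. Also,
$$\sum_{n\delta\le t}\delta H(n\delta-)\le\int_0^tH^*+\delta H^*(t).$$
Propositions 5, 6 and 7 therefore give
$$\Phi(t)+\frac{\theta_-}\kappa\int_0^tD\le\Phi(0)+CK\int_0^tH^*+CK\delta H^*(t)+\frac{CK^3N}\ell+CK^3\ell^{7/2}\int_0^t\sqrt{ND}.$$
The last term is at most $\frac{\theta_-}\kappa\int_0^tD+CK^6\kappa\ell^7N$, and $\kappa\ell^7\le1/\ell$. Recall that $\Phi$ is comparable to $H$. Taking the supremum in time and absorbing $CK\delta H^*$, we get
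$$H^*(t)\le CH(0)+\frac{CK^6N}\ell+CK\int_0^tH^* .$$
Gronwall's lemma, (6) and $\ell\ge cN^{\alpha/8}$ yield
$$H^*(T)\le e^{C\sqrt{\log N}}\,N^{1-\alpha/8}.\tag{21}$$

**Proof of (2).** Put $X=\sum_z(\eta_z-\mu_z)\chi(z)$. Since $|\chi|\le\langle v\rangle^2$, we have $\mathbb E_\nu e^{a|X|}\le2e^{Ca^2N}$ for all small $a>0$. Take $a=N^{-\alpha/16}$. The entropy inequality and (21) give
$$\frac{\mathbb E|X|}N\le\frac{H+\log2}{aN}+Ca\le CN^{-\alpha/17}.$$
Moreover, $N^{-1}\sum_z\mu_z\chi(z)=\int\chi M_t+O(N^{-10})$. This proves (2) for the chain.

We pass to the gas using Lemma 2. There are three contributions to the error.

* When the coupling succeeds, the two empirical averages differ by at most $CN^8\delta$.
* On $\mathcal G$ both averages are $O(N^2)$, so failure of the coupling contributes $O(N^{-6})$.
* By (4) and conservation of energy, the event $\mathcal G^c$ contributes at most $C(H_{\rm in}+1)/N\le CN^{-\alpha}$.

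This proves (2).

**Proof of (1).** We use the known observation that convergence of the conserved fields to an entropy-conserving flow forces the relative entropy to be small; compare [K].

Free flight preserves Lebesgue measure. By (A2), the collision part of $\mathcal L$ is symmetric with respect to it, and its rates are bounded on each invariant set $\{E\le\text{const}\}$. Hence the probability measure proportional to $e^{-E/2}d\omega$ is invariant, and relative entropy with respect to it does not increase. Since $E$ is conserved,
$$\int W_t\log W_t\le\int W_0\log W_0 .$$
It follows that
$$\mathcal H(W_t|M_t^{\otimes N})\le H_{\rm in}+\mathbb E\sum_i\log M_0(z_i(0))-\mathbb E\sum_i\log M_t(z_i(t)).$$
Apply (2) to fixed multiples of $\log M_0$ and $\log M_t$. The right-hand side is then at most
$$H_{\rm in}+N\Big(\int M_0\log M_0-\int M_t\log M_t\Big)+CN^{1-\alpha/17}.$$
The term in parentheses vanishes. Indeed, by the orthogonality noted after (13),
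$$\frac d{dt}\int M\log M=\int(1+\log M)\,\frac P\theta\,M=0 .$$
This proves (1). ∎

## References

[BHP] P. Buttà, M. Hauray, M. Pulvirenti, *Particle approximation of the BGK equation*, Arch. Ration. Mech. Anal. 240 (2021); arXiv:2002.10535.

[BPS] P. Buttà, M. Pulvirenti, S. Simonella, *From particle systems to the BGK equation*, arXiv:2301.11702.

[BO] N. Braxmeier-Even, S. Olla, *Hydrodynamic limit for a Hamiltonian system with boundary conditions and conservative noise*, Arch. Ration. Mech. Anal. 213 (2014).

[D] C. M. Dafermos, *The second law of thermodynamics and stability*, Arch. Ration. Mech. Anal. 70 (1979).

[DHM] Y. Deng, Z. Hani, X. Ma, *Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory*, arXiv:2503.01800.

[FN] E. Feireisl, A. Novotný, *Weak–strong uniqueness property for the full Navier–Stokes–Fourier system*, Arch. Ration. Mech. Anal. 204 (2012).

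[K] E. Kosygina, *The behavior of the specific entropy in the hydrodynamic scaling limit*, Ann. Probab. 29 (2001).

[L] L. Lovász, *Submodular functions and convexity*, in Mathematical Programming: The State of the Art, Springer, 1983.

[LP] M. Lachowicz, M. Pulvirenti, *A stochastic system of particles modelling the Euler equation*, Arch. Ration. Mech. Anal. 109 (1990).

[NY] B. Nachtergaele, H.-T. Yau, *Derivation of the Euler equations from quantum dynamics*, Comm. Math. Phys. 243 (2003); arXiv:math-ph/0209027.

[OVY] S. Olla, S. R. S. Varadhan, H.-T. Yau, *Hydrodynamical limit for a Hamiltonian system with weak noise*, Comm. Math. Phys. 155 (1993), 523–560.

[Y] H.-T. Yau, *Relative entropy and hydrodynamics of Ginzburg–Landau models*, Lett. Math. Phys. 22 (1991).
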